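\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[The $C^0$--energy inequality in finite volume]{The $C^0$--energy inequality in finite volume and the failure of semicontinuity of Hofer's norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On $\R^{2n}$, Hofer's $C^0$--energy inequality bounds the Hofer norm of a Hamiltonian diffeomorphism by its $C^0$ norm. We prove that, in every sufficiently large dimension, the Calabi invariant is the only local obstruction to this inequality on a manifold of finite volume. If $\phi$ is generated in a small Darboux ball of radius $r$ in a connected symplectic manifold $M$, then
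$$\Vert \phi \Vert_{M} \leq \frac{|\Cal(\phi)|}{\Vol(M)} + 8r\, d_{C^0}(\phi, \Id).$$
This is false on surfaces.

It follows that Hofer's norm is not $C^0$ lower semicontinuous on high-dimensional balls, tori and projective spaces, which answers the higher-dimensional form of a question of F.~Le Roux. It also follows that, in these dimensions, no $C^0$-continuous and uniformly Hofer-Lipschitz spectral invariants satisfy a Weyl law, and that a fixed ball contains arbitrarily many disjoint Hamiltonian images of a monotone product torus.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $(M^{2n}, \omega)$ be a connected symplectic manifold without boundary, closed or open. A smooth compactly supported Hamiltonian $H : [0,1] \times M \to \R$ generates a path $\phi_H = (\phi^t_H)_{t \in [0,1]}$, and the time-one maps form the group $\Ham_c(M)$. We record the ambient manifold in the notation for Hofer's norm and distance:
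$$\Vert \phi \Vert_M = \inf \Big\{ \int_0^1 (\max H_t - \min H_t)\, dt \; : \; \phi^1_H = \phi \Big\}, \qquad d_M(\phi, \psi) = \Vert \phi \psi^{-1} \Vert_M .$$
Let $B(r) \subset \R^{2n}$ be the open ball of radius $r$ about the origin. On $\Ham_c(B(r))$ we have the distance $d_{C^0}(\phi, \psi) = \max_x |\phi(x) - \psi(x)|$ and the Calabi homomorphism $\Cal(\phi^1_H) = \int_0^1 \int H_t\, \omega^n\, dt$. We use the same notation in any Darboux ball of $M$, and we put $\Vol(M) = \int_M \omega^n$.

Seyfaddini \cite{Se1, Se2} showed that spectral invariants, which bound Hofer's norm from below, obey Lipschitz estimates in the $C^0$ distance. In \cite{Se2} he used such estimates to find $C^0$-open sets outside large Hofer balls, as Entov, Polterovich and Py \cite{EPP} had done for $B(r)$. The spectral norm has since been proved $C^0$-continuous on aspherical manifolds \cite{BHS}, on projective spaces \cite{Sh} and on negatively monotone manifolds \cite{Ka}; see \cite{Al, Ma} for further applications to Hofer geometry. These results concern particular lower bounds for Hofer's norm. In this article we prove a $C^0$ estimate for the norm itself.

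The results are stated in Sections \ref{s:ineq}--\ref{s:emb}, and Section \ref{s:review} collects standard facts. In Section \ref{s:main} we deduce the main theorem from an embedding theorem, which is proved in Section \ref{s:well}. Section \ref{s:appl} contains the proofs of the applications.

\subsection{The $C^0$--energy inequality}\label{s:ineq}

Sikorav \cite{Si} proved that $\Vert \cdot \Vert_{\R^{2n}}$ is bounded on $\Ham_c(B(r))$. Hofer \cite{H93} sharpened this to $\Vert \phi \Vert_{\R^{2n}} \leq C r\, d_{C^0}(\phi, \Id)$. Both proofs spread an isotopy over an unlimited number of disjoint balls. In finite volume there is no room to do so, and both statements fail, because
$$\Vert \phi \Vert_{B(R)} \geq |\Cal(\phi)| / \Vol(B(R)).$$
On surfaces they fail on the kernel of $\Cal$ as well. By Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS2} and by Polterovich and Shelukhin \cite{PS}, the Calabi kernel of an arbitrarily small disc is unbounded in $\Ham(S^2)$. Our main theorem says that nothing of this kind happens in high dimensions.

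\begin{thm}\label{t:main}
There is an integer $n_0$ such that for every $n \geq n_0$ there is $R = R(n) \geq 4$ with the following property. If $r>0$, $\phi \in \Ham_c(B(r))$ and $\Cal(\phi) = 0$, then
$$\Vert \phi \Vert_{B(Rr)} \leq 8r\, d_{C^0}(\phi, \Id).$$
In particular, $\Vert \phi \Vert_{B(Rr)} \leq 16 r^2$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item We do not compute $n_0$. It depends on the length of one relation in the Hamiltonian group of the two-dimensional disc. The theorem is false for $n=1$, and we do not decide it for $2 \leq n < n_0$.
\item Some enlargement of the ball is necessary, since $\ker(\Cal)$ is unbounded for $\Vert \cdot \Vert_{B(r)}$ by \cite{BEP}. The theorem is local: it says nothing about $C^0$-small diffeomorphisms whose support fills a closed manifold.
\end{enumerate}
\end{rem}

For the rest of the introduction we assume that $n \geq n_0$. A \emph{small ball of radius $r$} in $M$ is the image $B$ of $B(r)$ under a symplectic embedding of $B(Rr)$ into $M$.

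\subsection{Applications to Hofer geometry}\label{s:hofer}

We say that a manifold $M$ of finite volume has the \emph{descent property} in either of two cases:
\begin{itemize}
\item $M$ is open and the Calabi homomorphism descends from the universal cover to $\Ham_c(M)$;
\item $M$ is closed and the asymptotic spectral invariant $\bar c(1, \cdot)$ of a mean-normalized Hamiltonian depends only on its time-one map.
\end{itemize}
Examples are exact manifolds of finite volume, closed symplectically aspherical manifolds \cite{Sc}, projective spaces \cite{EP03}, and the further classes in \cite{Mc10}. On such manifolds we can compute Hofer's norm on a small ball up to a $C^0$-small error.

\begin{thm}\label{t:formula}
Let $M$ have finite volume, let $B \subset M$ be a small ball of radius $r$, and let $\phi \in \Ham_c(B)$. Then
$$\Vert \phi \Vert_M \leq \frac{|\Cal(\phi)|}{\Vol(M)} + 8r\, d_{C^0}(\phi, \Id).$$
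If $M$ has the descent property, then also $\Vert \phi \Vert_M \geq |\Cal(\phi)| / \Vol(M)$.
\end{thm}

The lower bound is known \cite{EP03, Os}; the upper bound is new.

Le Roux \cite{Le} studied the sets $\mathcal{E}_A = \{ \phi : \Vert \phi \Vert_M > A \}$ when $M$ is a disc. He asked whether they have interior points in the $C^0$ topology, which is the question treated in \cite{EPP, Se2}. He also asked whether Hofer's norm is lower semicontinuous, that is, whether these sets are open. In high dimensions the second question has a negative answer.

\begin{thm}\label{t:lsc}
Suppose that $M$ has the descent property. For all $\epsilon, A > 0$ there are $\phi, \phi_1, \phi_2, \ldots \in \Ham_c(M)$, supported in one Darboux ball, such that
$$\phi_j \to \phi \text{ uniformly}, \qquad \Vert \phi_j \Vert_M < \epsilon \text{ for all } j, \qquad \Vert \phi \Vert_M > A.$$
Thus the $C^0$ closure in $\Ham_c(M)$ of every Hofer ball is Hofer unbounded, and no $\mathcal{E}_A$ with $A>0$ is $C^0$-open.
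\end{thm}

Our methods do not settle this question on surfaces.

\subsection{Spectral invariants and the Calabi homomorphism}\label{s:spec}

On surfaces there are sequences of $C^0$-continuous, uniformly Hofer-Lipschitz spectral invariants that converge to the Calabi invariant. This \emph{Weyl law} underlies the proof of the simplicity conjecture \cite{CGHS1} and the extension of $\Cal$ to the hameomorphisms of Oh and M\"uller \cite{CGHMSS, OM}. Theorem \ref{t:main} restricts every invariant of this type in high dimensions, however it is constructed.

\begin{cor}\label{c:spec}
Let $c : \Ham_c(B(Rr)) \to \R$ be $L$-Lipschitz for Hofer's distance, with $c(\Id) = 0$.
\begin{enumerate}
\item If $\phi, \psi \in \Ham_c(B(r))$ have the same Calabi invariant, then $|c(\phi) - c(\psi)| \leq 8Lr\, d_{C^0}(\phi, \psi)$.
\item If $c$ is $C^0$-continuous on $\Ham_c(B(r))$, then $|c| \leq 16 L r^2$ there. Hence no sequence of such functions with a common constant $L$ converges pointwise on $\Ham_c(B(r))$ to a non-zero multiple of $\Cal$.
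\item If $c$ is a homogeneous quasimorphism, then its restriction to $\Ham_c(B(r))$ is a multiple of $\Cal$.
\end{enumerate}
\end{cor}

A \emph{topological Hamiltonian flow} \cite{OM} is a uniform limit of smooth Hamiltonian flows whose Hamiltonians converge in the norm $\int_0^1 (\max H_t - \min H_t)\, dt$.

\begin{cor}\label{c:hameo}
Every $\phi \in \Ham_c(B(r))$ is the time-one map of a topological Hamiltonian flow in $B(Rr)$ whose Hamiltonian has total integral zero. Hence the formula defining $\Cal$ is not well defined on hameomorphisms.
\end{cor}

\subsection{An embedding theorem}\label{s:emb}

Put $m = n-1$ and write points of $\R^{2n}$ as $(z, q, p)$ with $z \in \R^{2m}$. For $J \geq 1$ consider the dyadic grid
$$\Sigma_J = \{ z \in [0,1]^{2m} : \text{some coordinate of } z \text{ lies in } 2^{-J} \Z \}.$$
Let $\Omega_0 = (-7,7)^{2n}$. The next theorem supplies the room that Hofer's argument needs.

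\begin{thm}\label{t:well}
For every $n \geq n_0$ there is a ball $X \supset \Omega_0$ in $\R^{2n}$ with the following property. For all $J, N \geq 1$ there is an open neighborhood $O \subset \R^{2m}$ of $\Sigma_J$ such that the inclusion $\Omega_0 \to X$ extends to a symplectic embedding of
$$\Omega = \Omega_0 \cup \big( O \times (-1,2) \times (-N, 0) \big)$$
into $X$.
\end{thm}

The point is that $X$ depends neither on the length $N$ nor on the mesh of the grid. One consequence concerns Lagrangian packing. Infinite packings by irrational product tori follow from Chekanov's classification \cite{Ch}; see \cite{Br}. Finite bounds for certain tori in dimension four are proved in \cite{PS}.

\begin{cor}\label{c:pack}
The ball $X$ contains arbitrarily many pairwise disjoint images under $\Ham_c(X)$ of the product of $n$ circles of area $1$.
\end{cor}

Here is the idea of the proofs. Up to a small Hofer error, a Hamiltonian of mean zero can be cut down to a neighborhood of a fine grid. Theorem \ref{t:well} then lets us run Hofer's argument inside $X$.

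Theorem \ref{t:well} comes from a one-sided energy bound for Hamiltonians concentrated near the grid. To obtain it, we fix a relation of length $\ell$ in the Hamiltonian group of a disc and perform it in $k$ coordinate planes at once. This gives an inequality in which $k$ copies of a non-negative quantity are bounded by a number of copies that does not depend on $k$. For large $k$ the quantity must vanish.

Several ingredients are borrowed. The rearrangement in Section \ref{s:main} is due to Sikorav and Hofer. One-sided energies and the associated order come from Eliashberg--Polterovich \cite{ElP00} and McDuff \cite{Mc02}. Contractible loops were used to produce embeddings by Eliashberg, Kim and Polterovich \cite{EKP}, and group relations to produce packings by Edtmair \cite{Ed}. We use Traynor's embeddings \cite{Tr} and Chekanov's equivalences of tori \cite{Ch}. The idea that a large fiber can outweigh a fixed base was suggested by the torus bundles of Wu \cite{Wu}. The closest relative of Theorem \ref{t:well} known to us is Guth's embedding of polydiscs \cite{Gu}.

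\section{Review of Hofer geometry}\label{s:review}

For the facts in this section see \cite{HZ, P}, unless another source is given. We use $\omega = \sum dq_i \wedge dp_i$ and $dH = \iota_{X_H} \omega$. The path $\phi_H \phi_G$ is generated by $H_t + G_t \circ (\phi^t_H)^{-1}$, and $\phi_G^{-1} \phi_H$ is generated by $(H_t - G_t) \circ \phi^t_G$. Write $[f,g] = fgf^{-1}g^{-1}$. Hofer's distance is bi-invariant, and
\begin{equation}\label{e:basic}
\begin{gathered}
d_M(\phi^1_H, \phi^1_G) \leq 2 \max |H - G|, \qquad \Vert [f,g] \Vert_M \leq 2 \Vert g \Vert_M, \\
\Vert [f, \phi^1_G] \Vert_M \leq 2 \max |G \circ f - G|.
\end{gathered}
\end{equation}
If $\sigma$ displaces $\supp f \cup \supp g$, then \cite{ElP93}
\begin{equation}\label{e:comm}
[f,g] = [[f,\sigma], g], \qquad \text{so} \qquad \Vert [f,g] \Vert_M \leq 4 \Vert \sigma \Vert_M .
\end{equation}

\medskip
\noindent \textbf{Suspension.} Let $\gamma_{s,q}$ be a smooth family of Hamiltonian diffeomorphisms of a symplectic vector space $Z$, with $\gamma_{0,q} = \Id$. Here $s \in [0,1]$, and $q$ lies in a line or a circle. Let $K_{s,q}$ and $G_{s,q}$ generate the family in the $q$ and $s$ directions. Our Hamiltonians will be compactly supported, or quadratic, or sums of compactly supported functions on separate factors. With these normalizations Banyaga's identity reads
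$$\partial_s (K_{s,q} \circ \gamma_{s,q}) = (\partial_q G_{s,q}) \circ \gamma_{s,q}.$$
Regard $G_{s,q}(z)$ as a function of $(z,q,p)$, with $s$ as time. By the identity, its flow is
\begin{equation}\label{e:susp}
\Psi_s(z,q,p) = \big( \gamma_{s,q}(z),\; q,\; p - K_{s,q}(\gamma_{s,q}(z)) \big).
\end{equation}

\medskip
\noindent \textbf{The plane.} On $\C$ put $x = \pi |z|^2$. A \emph{radial} function is a smooth function of $x$.
\begin{enumerate}
\item[(P1)] For all $a, \epsilon > 0$ there is a symplectic embedding $\psi$ of $\{x \leq a\}$ into the strip $(0,1)_q \times (0,\infty)_p$ with $p \circ \psi \leq x + \epsilon$; see \cite{Tr} and \cite[Section 3.1]{Schl}.
\item[(P2)] For $\ell \geq 1$, the map $P_\ell(q,p) = \sqrt{\ell p/\pi}\, e^{-2\pi i q/\ell}$ is a symplectomorphism from $\R/\ell\Z \times (0,\infty)$ to $\C \setminus \{0\}$, and $x \circ P_\ell = \ell p$.
\item[(P3)] Let $D$ be an open disc. Every symplectic embedding into $D$ of a closed disc or rectangle contained in $D$ extends to an element of $\Ham_c(D)$.
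\item[(P4)] The group $\Ham_c(D)$ is contractible, by the theorems of Smale and Moser. The kernel of its Calabi homomorphism is simple \cite{Ba}.
\end{enumerate}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

In this section we assume Theorem \ref{t:well}. Let $z_1 \in \R^2$ be the first pair of coordinates on $\R^{2n}$. A \emph{cell function of level $J$} is a smooth $2^{-J}\Z^2$-periodic function $b(z_1)$, with values in $[0,1]$, that vanishes near the boundaries of the dyadic squares of side $2^{-J}$.

\begin{lem}\label{l:thin}
Let $H$ be supported in $(-1,1)^{2n}$ and satisfy $\int H_t\, \omega^n = 0$ for all $t$. Then
$$d_{\Omega_0} \big( \phi^1_H,\, \phi^1_{(1-b)H} \big) \to 0 \quad \text{as } J \to \infty,$$
uniformly over all cell functions $b$ of level $J$.
\end{lem}

The proof of the lemma is postponed to the end of the section.

\begin{proof}[Proof of Theorem \ref{t:main}]
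A ball of radius $r$ lies in a cube of side $2r$. By translation and scaling it therefore suffices to prove
$$\Vert \phi \Vert_X \leq 4\, d_{C^0}(\phi, \Id)$$
for $\phi \in \Ham_c((0,1)^{2n})$ with $\Cal(\phi) = 0$. Fix $\delta > d_{C^0}(\phi, \Id)$.

The maps $\lambda \phi(\cdot/\lambda)$, $0 < \lambda \leq 1$, have Calabi invariant zero and are $\delta$-close to the identity. For small $\lambda$, join this map to the identity within the Calabi kernel of a cube of diameter less than $\delta$. We obtain a Hamiltonian $H$, supported in $(0,1)^{2n}$, such that
$$\phi^1_H = \phi, \qquad \int H_t\, \omega^n = 0, \qquad d_{C^0}(\phi^t_H, \Id) \leq \delta \quad \text{for all } t.$$

Let $T^t$ be the translation $p \mapsto p - t$, which is generated by $q$. Write $\psi[l] = T^l \psi T^{-l}$. Fix an integer $k \geq 1$ and put $\psi_j = \phi_H^{1 - j/k}$ for $0 \leq j \leq k$. The path $t \mapsto \psi_j T^t \psi_j^{-1} T^{-t}$ ends at $\xi_j = \psi_j\, \psi_j^{-1}[1]$. Its Hamiltonian is
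$$\Xi_{j,t} = (q - q \circ \psi_j) \circ T^{-t} \circ \psi_j^{-1}.$$
This function is supported in $(0,1)^{2n-1} \times (-1,1)$, has mean zero, and satisfies $|\Xi_{j,t}| \leq \delta$.

For a cell function $b$, put
$$\psi_j' = \phi^{1 - j/k}_{(1-b)H}, \qquad \xi_j' = \phi^1_{(1-b)\Xi_j}.$$
Fix $\epsilon > 0$. By Lemma \ref{l:thin} we can choose $J$ so that, for every $b$ of level $J$ and every $j$, the maps $\psi_j'$, $\psi_j'[1]$, $\xi_j'$ are $\epsilon$-close in $d_{\Omega_0}$ to $\psi_j$, $\psi_j[1]$, $\xi_j$ respectively. Apply Theorem \ref{t:well} with this $J$ and $N = 2k+2$, to get $O$ and $\Omega$. Only now choose $b$, so that the compact set
$$S = \{ z \in [0,1]^{2m} : z_1 \in \supp(1-b) \}$$
lies in $O$.

The Hamiltonians of $\psi_j'$, $\psi_j'[1]$ and $\xi_j'$ are supported in $S \times [0,1] \times [-1,1]$. For $0 \leq t \leq 2k$, the translation $T^t$ keeps this set in $\Omega$. Hence on this set $T^l$ agrees with an element of $\Ham_c(\Omega)$ for $0 \leq l \leq 2k$. Conjugation invariance gives
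\begin{equation}\label{e:slots}
d_\Omega \big( \xi_j'[l],\; \psi_j'[l]\, \psi_j'^{-1}[l+1] \big) \leq 3\epsilon, \qquad 0 \leq l \leq 2k.
\end{equation}
Define
$$A_0 = \prod_{j=0}^{k-1} \psi_j'[2j]\, \psi_j'^{-1}[2j+1], \qquad A_1 = \prod_{j=0}^{k-1} \psi_j'[2j+1]\, \psi_j'^{-1}[2j+2].$$
The maps $\xi_j'[2j]$ are generated by Hamiltonians with disjoint supports and absolute value at most $\delta$. The same is true of the maps $\xi_j'[2j+1]$. By \eqref{e:slots}, each of $A_0$ and $A_1$ has norm at most $2\delta + 3k\epsilon$ in $\Omega$.

The maps $\psi_i'[l]$ and $\psi_j'[l']$ commute when $l \neq l'$, and $\psi_k' = \Id$. Therefore
$$A_0 A_1 = \psi_0' \prod_{j=1}^{k} (\psi_j' \psi_{j-1}'^{-1})[2j].$$
The factors of the last product are generated by Hamiltonians with disjoint supports and absolute value at most $\max |H| / k$. Since $d_{\Omega_0}(\phi, \psi_0') \leq \epsilon$, we conclude that
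$$\Vert \phi \Vert_X \leq \Vert \phi \Vert_\Omega \leq 4\delta + (6k+1)\epsilon + \frac{2 \max |H|}{k}.$$
The ball $X$ is independent of all our choices. Let $\epsilon \to 0$, then $k \to \infty$, and finally $\delta \to d_{C^0}(\phi, \Id)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:thin}]
Write points as $(z_1, y)$ with $y \in \R^{2n-2}$. Write $f \approx g$ if $d_{\Omega_0}(f,g) \to 0$ as $J \to \infty$, uniformly in $b$. Constants $C$ are independent of $J$, of $b$, and of the number $k$ of time steps used below.

For $G$ supported in $(-2,2)^{2n}$ put
$$G^\flat(z_1, y) = b(z_1)\, G(z_1^*, y),$$
where $z_1^*$ is the center of a dyadic square of level $J$ containing $z_1$. This function is smooth, and $|G^\flat - bG| \leq C 2^{-J}$. Its flow preserves $b$, keeps $z_1$ in its square, and moves $y$ with speed at most $\max |\nabla G|$. It is compactly supported in the set $U_J$ of points of $(-2,2)^{2n}$ for which $z_1$ lies in an open square of level $J$.

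\medskip
\noindent \textbf{Step 1: Translations.} Let $A \subset U_J$ be compact, and write $z_1 = (q_1, p_1)$. There is a smooth $2^{-J}$-periodic function $s(p_1)$ with $|s| \leq 2^{-J}$ and $s' = 1$ near the projection of $A$. A cut-off multiple of $s$ translates $A$ along the $q_1$-axis by any amount in $[-4,4]$, with Hofer norm at most $8 \cdot 2^{-J}$. The same holds for the $p_1$-axis. Translation by $4$ displaces $A$. By \eqref{e:comm}, all commutators in $\Ham_c(U_J)$ have norm at most $32 \cdot 2^{-J}$ in $\Omega_0$.

\medskip
\noindent \textbf{Step 2: Additivity.} Let $F$ and $G$ be autonomous. The description of the flows gives $|G^\flat \circ \phi^{-t}_{F^\flat} - G^\flat| \leq Ct$. Hence $\phi^{1/k}_{F^\flat} \phi^{1/k}_{G^\flat}$ is within $C/k^2$ of $\phi^{1/k}_{(F+G)^\flat}$, and the $k$-th powers of these two maps are within $C/k$ of each other. Reordering the factors takes at most $k^2$ commutators in $\Ham_c(U_J)$. Letting $J \to \infty$ and then $k \to \infty$, we get
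$$\phi^1_{(F+G)^\flat} \approx \phi^1_{F^\flat}\, \phi^1_{G^\flat}.$$
If $G$ depends on time, approximate it uniformly by Hamiltonians that are piecewise constant in time. It follows that $\phi^1_{G^\flat} \approx \phi^1_{\bar G^\flat}$, where $\bar G = \int_0^1 G_t\, dt$.

\medskip
\noindent \textbf{Step 3: Mean zero.} By Step 2 and \eqref{e:basic}, the autonomous $F$ with $\phi^1_{F^\flat} \approx \Id$ form an additive group that is closed under uniform limits. We claim that this group contains $G \circ \tau - G$, whenever $G$ is supported in $(-1,1)^{2n}$ and $\tau$ is a translation by $2^{-l}$, $l \geq 1$, along a coordinate axis.

For $J \geq l$ we have $(G \circ \tau)^\flat = G^\flat \circ \tau$. If $\tau$ moves $z_1$, then by Step 1 the flows of $G^\flat \circ \tau$ and $G^\flat$ are conjugate by a map of norm $O(2^{-J})$. If $\tau$ moves $y$, they are conjugate in $\Ham_c(U_J)$, and so differ by a commutator in that group. This proves the claim.

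A function of mean zero supported in $(-1,1)^{2n}$ is a sum of partial derivatives of functions supported there. It is thus a uniform limit of sums of differences as in the claim. Together with Step 2, this shows that
$$\beta^t := \phi^t_{-H^\flat} \approx \Id \qquad \text{for each fixed } t.$$

\medskip
\noindent \textbf{Step 4: Conclusion.} By \eqref{e:basic}, $\phi^1_{(1-b)H} \approx \phi^1_{H - H^\flat}$. The latter map equals $\beta^1 \phi^1_{H'}$, where $H'_t = H_t \circ \beta^t$. Put $t_i = i/k$. On $[t_i, t_{i+1}]$ we have
$$|H_t \circ \beta^t - H_t \circ \beta^{t_i}| \leq C (2^{-J} + 1/k).$$
Over this interval, the flow of $H_t \circ \beta^{t_i}$ is conjugate by $\beta^{t_i}$ to the flow of $H_t$. Therefore
$$d_{\Omega_0}(\phi^1_{H'}, \phi^1_H) \leq C (2^{-J} + 1/k) + 2 \sum_{i<k} \Vert \beta^{t_i} \Vert_{\Omega_0}.$$
Let $J \to \infty$ and then $k \to \infty$.
\end{proof}

\section{Proof of Theorem \ref{t:well}}\label{s:well}

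We work in $\R^{2m} = \C^m$. Below, $W$ is an open ball, an open cube, or a finite disjoint union of open cubes. Smooth families in $\Ham_c(W)$ are required to have a common compact support. A \emph{path} is a smooth family $\phi = (\phi^s)_{s \in [0,1]}$ with $\phi^0 = \Id$. Paths are multiplied pointwise.

\begin{defn}
The \emph{upper energy} $E_W(\phi)$ of a path $\phi$ is the infimum of the numbers $C$ for which there is a smooth family $\Theta_{s,t} \in \Ham_c(W)$, $s, t \in [0,1]$, such that
$$\Theta_{0,t} = \Theta_{s,0} = \Id, \qquad \Theta_{s,1} = \phi^s,$$
and the compactly supported Hamiltonian of $t \mapsto \Theta_{s,t}$ is at most $C$ everywhere, for all $s$.
\end{defn}

No lower bound is imposed on these Hamiltonians. The upper energy has the following properties.
\begin{enumerate}
\item[(E1)] $E_W(\phi\psi) \leq E_W(\phi) + E_W(\psi)$. If the sets $W_i \subset W$ are disjoint, then $E_W(\prod \phi_i) \leq \max E_{W_i}(\phi_i)$.
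\item[(E2)] $E_W(\phi_G^{-1} \phi_F) \leq \max(F - G)$. In particular, $E_W(\phi_F) \leq E_W(\phi_G)$ when $F \leq G$.
\item[(E3)] Let $\phi$ be a path and $g^s$ any smooth family. If both are supported in a set displaced by $\phi^1_S$, where $S$ is compactly supported in $W$, then $E_W([\phi, g]^{\pm 1}) \leq 4 \max |S|$.
\end{enumerate}
For (E1), multiply the families. For (E2), apply $\Theta_{s,t} = \phi^{st}$ to $\phi = \phi_G^{-1}\phi_F$. For (E3), take $\Theta_{s,t} = [[\phi^s, \phi^t_S], g^s]^{\pm 1}$ and use \eqref{e:comm}. Note also that conjugation by a homothety of ratio $\lambda$ multiplies the upper energy by $\lambda^2$.

The main step is the following estimate. We then take $n_0 = m_0 + 1$.

\begin{thm}\label{t:upper}
There is $m_0$ such that for every $m \geq m_0$ there are a cube $W_* \subset \R^{2m}$ and a constant $C_*$ with the following property. For all $J, N \geq 1$ there is $F \in C_c^\infty(W_*)$ with $F \geq 0$, $F = 1$ near $\Sigma_J$, and
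$$E_{W_*}(\phi_{NF}) < C_*.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{t:well}]
Apply Theorem \ref{t:upper} with $4N$ in place of $N$. Let $\Theta_{s,t}$ be a family realizing the bound $C_*$, and let $O$ be the interior of $\{F = 1\}$. Fix a smooth function $\lambda$ with $0 \leq \lambda' \leq 1$, equal to $0$ near $(-\infty, -2]$ and to $1$ near $[3, \infty)$, with $\lambda' = 1/4$ on $[-1,2]$. Put
$$\gamma_{s,q} = \begin{cases} \phi_{4NF}^{\,s\lambda(q)} & \text{if } q \leq 3, \\ \Theta_{s,\, 1 - \lambda(q-5)} & \text{if } q \geq 3. \end{cases}$$
This family is smooth. It is the identity when $s = 0$ or $q \notin [-2,8]$. Its $q$-Hamiltonian satisfies $K_{s,q} \geq -C_*$ everywhere, and $K_{1,q} = N$ on $O$ for $q \in [-1,2]$.

Fix an open ball $Y$ in $(z,q)$-space containing $[-7,7]^{2m+1}$ and $\overline{W_*} \times [-2,8]$. Let $\chi(p)$ equal $1$ for $p \leq -8$ and $0$ for $p \geq -7$. The Hamiltonian $\chi(p) G_{s,q}(z)$ has a bounded vector field. Its flow $\Phi_s$ preserves $Y \times \R$ and is the identity on $\{p \geq -7\}$.

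Put $h = C_* + 9$. The trajectories \eqref{e:susp} that start on $\{p = -h\}$ remain in $\{p \leq -9\}$, so they are trajectories of $\Phi_s$. Thus $\Phi_1$ takes this hyperplane to the graph $\{p = -h - K_{1,q}(z)\}$, and
$$\Phi_1 \big( Y \times (-h, 7) \big) = \{ (z,q) \in Y, \;\; -h - K_{1,q}(z) < p < 7 \}.$$
The right-hand side contains $\Omega$. So $\Phi_1^{-1}$ is the required embedding, for any ball $X$ containing $Y \times (-h,7)$.
\end{proof}

We next reduce Theorem \ref{t:upper} to a single scale. Let $\Gamma \subset \C$ be the union of the boundaries of the four unit squares that make up $[0,2]^2$.

\begin{prop}\label{p:one}
There is $m_0$ such that for every $m \geq m_0$ there are a cube $W$ and a constant $C$ with the following property. For each $N$, the set $\Gamma \times [0,2]^{2m-2}$ has a neighborhood $O_N \subset W$ such that $E_W(\phi_F) \leq C$ for all $F \in C_c^\infty(O_N)$ with $F \leq N$.
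\end{prop}

\begin{proof}[Proof of Theorem \ref{t:upper}]
For $1 \leq i \leq m$ let $S_i = \{ z \in [0,1]^{2m} : z_i \in \frac12 \Gamma \}$. After scaling and permuting the complex coordinates, the conclusion of Proposition \ref{p:one} holds for each $S_i$. We may use a common constant $C$ and a common cube $W = (-\nu, \nu)^{2m}$, with $\nu$ an integer.

For a dyadic cube $I \subset [0,1]^{2m}$ of side $2^{-j}$, let $S_{i,I}$ and $W_I$ be the images of $S_i$ and $W$ under the homothety from $[0,1]^{2m}$ to $I$. Given $J$ and $N$, choose $\epsilon > 0$ so that
\begin{equation}\label{e:scale}
E_{W_I}(\phi_{NF}) \leq 4^{-j} C
\end{equation}
whenever $j < J$, $F \leq 1$, and $F$ is supported within distance $\epsilon$ of $S_{i,I}$. Distances in this proof are taken in the maximum norm.

Choose smooth functions $G_J, G_{J-1}, \ldots, G_0 : \C \to [0,1]$, in this order, as follows.
\begin{itemize}
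\item For $j \geq 1$, $G_j$ is compactly supported in the union of the open dyadic squares of side $2^{-j}$ in $[0,1]^2$. It equals $1$ at the points of these squares at distance at least $\epsilon$ from their boundaries.
\item $G_0$ equals $1$ near $[0,1]^2$ and is supported within distance $\epsilon$ of it.
\item $G_j = 1$ near $\supp G_{j+1}$, for $0 \leq j < J$.
\end{itemize}
By the last condition these functions Poisson commute. The function $F = \prod_i G_0(z_i) - \prod_i G_J(z_i)$ is non-negative and equals $1$ near $\Sigma_J$. It is the sum, over $0 \leq j < J$ and $1 \leq i \leq m$, of the commuting functions
$$F_{j,i} = \prod_{l<i} G_{j+1}(z_l) \cdot (G_j - G_{j+1})(z_i) \cdot \prod_{l>i} G_j(z_l).$$

Each $F_{j,i}$ is a sum of functions with disjoint supports, one for each cube $I$ of side $2^{-j}$, to which \eqref{e:scale} applies. Divide these cubes into $(2\nu)^{2m}$ classes, so that within each class the sets $W_I$ are disjoint. All the $W_I$ lie in $W_* = (-\nu-1, \nu+1)^{2m}$. By (E1),
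$$E_{W_*}(\phi_{NF}) \leq m (2\nu)^{2m} C \sum_{j \geq 0} 4^{-j}.$$
This bound is independent of $J$ and $N$.
\end{proof}

\subsection{An ordered group}

To prove Proposition \ref{p:one} we compute modulo bounded upper energy. Let $\mathcal{G}$ be the group of sequences $(\phi_N)_{N \geq 1}$ of paths that are supported in some ball independent of $N$. Let $\mathcal{G}_-$ consist of the sequences for which $\sup_N E_W(\phi_N) < \infty$ for some ball $W$. By (E1) and (E3), $\mathcal{G}_-$ is a submonoid containing all commutators. Hence
$$\mathcal{Z} = \mathcal{G} / (\mathcal{G}_- \cap \mathcal{G}_-^{-1})$$
is an abelian group. We write it additively, and we order it by declaring the classes of elements of $\mathcal{G}_-$ to be $\leq 0$.

Let $F = (F_N)$ be a sequence of smooth autonomous functions supported in a common ball. Denote by $[F] \in \mathcal{Z}$ the class of $(\phi_{NF_N})_N$. A single function is regarded as a constant sequence. We will use three rules.
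\begin{enumerate}
\item[(R1)] If $\{F_N, G_N\} = 0$ for all $N$, then $[F \pm G] = [F] \pm [G]$.
\item[(R2)] If $F_N \leq G_N + O(1/N)$ uniformly, then $[F] \leq [G]$.
\item[(R3)] If $g_N \in \Ham_c(W)$ for a ball $W$ independent of $N$, then $[F \circ g^{-1}] = [F]$.
\end{enumerate}
The first holds because the flows commute. The other two follow from (E2) and (E3).

In (R3) only the restriction of $g_N$ to the support of $F_N$ matters. After cutting off, the rule applies to any Hamiltonian isotopies under which these supports stay in a fixed bounded set. In particular it applies to translations and to permutations of the complex coordinates. By (P3), it also applies to maps $\psi_N \times \Id$, where the $\psi_N$ are symplectic embeddings of planar discs or rectangles with uniformly bounded domains and images.

For a radial function $v$ put
$$\Delta v(x) = v(x/2) - 2v(x).$$
Fix a smooth non-increasing function $u : \R \to [0,1]$ that equals $1$ on $(-\infty, 1/4]$ and satisfies $u(x) + u(1-x) = 1$. Put
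$$U(x) = u(x-4) - 9u(x).$$
The integral of $U$ over $[0,\infty)$ is zero. So is that of $\Delta v$, when $v$ has compact support.

\begin{lem}\label{l:pack}
Write points of $\C^m$ as $(z,z')$ with $z \in \C$, and let $x = \pi|z|^2$.
\begin{enumerate}
\item If $v(x,z') \geq 0$ is smooth, compactly supported and non-increasing in $x$, then $2[v] \leq [v(x/2, z')]$.
\item There are smooth functions $Q_N \geq 0$ on $\C$, equal to $1$ near $\Gamma$ and with uniformly bounded supports, such that $[Q(z)A(z')] \leq [U(x)A(z')]$ for every smooth compactly supported $A \geq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\psi$ as in (P1), with $\epsilon = 1/N$, on a disc whose interior contains the projection of $\supp v$. The embeddings $P_2 \circ \psi$ and $P_2 \circ (\psi + (1,0))$ have disjoint images. Each sends a point of action $x$ to a point of action at most $2(x + 1/N)$. So the two push-forwards of $v$ have disjoint supports, and their sum is at most $v(x/2, z') + O(1/N)$. Apply (R1)--(R3).

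(2) We omit the factor $A$, since multiplication by it preserves all the commutation relations and inequalities below. Take $\psi$ as in (P1), with $a = 7/8$ and $\epsilon = 1/(10N)$. Let $B_1$ be the push-forward of $u(x)$ by $\psi$. It is supported in $(0,1)^2$, and $B_1 \leq u(p) + O(1/N)$. Let $B_2$ be the image of $B_1$ under the half-turn of the square. Then
$$B_1 + B_2 \leq u(p) + u(1-p) + O(1/N) = 1 + O(1/N).$$
Choose $G_N \in C_c^\infty((0,1)^2)$, with values in $[0,1]$, equal to $1$ near the supports of $B_1$ and $B_2$. Since $G_N$ commutes with $B_1$,
$$[G] = [B_1] + [G - B_1] \geq [B_1] + [B_2] = 2[u].$$

Next choose $F_N$, with values in $[0,1]$, equal to $1$ near $[0,2]^2$ and supported within distance $1/N$ of it. An affine symplectic map takes its support into $(0,1) \times (0, 4 + \epsilon')$, where $\epsilon' = O(1/N)$. Place above it the translate of $B_1$ by $(0, 4+\epsilon')$, and apply $P_1$. We get two functions with disjoint supports whose sum is at most $u(x-4) + O(1/N)$. Hence
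$$[F] + [u] \leq [u(x-4)].$$

Let $Q_N$ be $F_N$ minus the four translates of $G_N$ to the unit squares of $[0,2]^2$. These five functions commute, so $[Q] = [F] - 4[G] \leq [u(x-4)] - 9[u] = [U]$.
\end{proof}

\subsection{Translating an action variable}

From now on $m = k+3$. The coordinates on $\C^m$ are $(z_0, z_1, \ldots, z_k, w_1, w_2)$, and
$$x_i = \pi|z_i|^2, \qquad y_i = \pi|w_i|^2, \qquad \mu = y_1 - y_2.$$
All functions of the $x_i$ and $y_i$ commute with each other, and we apply (R1) to them without comment. The choices in this subsection do not depend on $k$.

Fix a smooth function $f(y_1,y_2) \geq 0$ on $\C^2$ that has compact support in $\{\mu > 0\}$ and is positive on some translate of $[0,2]^4$. On its support, $0 < \mu_0 \leq \mu \leq \mu_1$ for some constants $\mu_0, \mu_1$.

The Hamiltonian $-\mu$ generates a loop in $SU(2)$ of period $1$. Since $SU(2)$ is simply connected, there is a smooth homotopy $\gamma_{s,q}$ from the constant loop to this one. Choose $a_0$ larger than the absolute values of its quadratic $q$-Hamiltonians on a ball about the origin containing $\supp f$. Put $a = a_0 + \mu_1$.

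Fix a smooth non-increasing function $\theta$ that equals $1$ on $(-\infty,-1]$, equals $0$ on $[1,\infty)$, and satisfies
\begin{equation}\label{e:theta}
\sum_{l \in \Z} \theta'(x+l) = -1.
\end{equation}
For instance, $-\theta'$ can be a mollification of the indicator function of $[-\frac12, \frac12]$. Put
$$\theta_c(x) = \theta \big( (x-c)/\mu \big).$$
The dependence on $\mu$ is suppressed from the notation. These functions will only be used over $\supp f$. For $c, c' \geq a$ we have $\theta_c = 1$ on $(-\infty, a_0]$ and $\int_0^\infty (\theta_c - \theta_{c'})\, dx = c - c'$.

\begin{lem}\label{l:trans}
Let $h = \sum_i e_i\, \theta_{c_i}(x_0/\ell_i)$ be a finite sum in which the $\ell_i$ are positive integers, and $e_i$ and $c_i \geq a$ are smooth functions of $(x_1, \ldots, x_k, y_1, y_2)$. Suppose that each $e_i$ has compact support in $\C^k \times \supp f$. If
$$\sum_i e_i = 0 \qquad \text{and} \qquad \int_0^\infty h\, dx_0 = 0$$
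identically, then $[h] = 0$.
\end{lem}

\begin{proof}
Use $P_1$ in the variable $z_0$, so that $p = x_0$, and consider the suspension \eqref{e:susp} of the homotopy above. Trajectories that start in $\{x_0 \geq a_0,\ w \in \supp f\}$ remain in $\{x_0 > 0\}$. The time-one map replaces $x_0$ by $x_0 + \mu$ and preserves the other action variables. By (R3),
\begin{equation}\label{e:chek}
[g(x_0 - \mu, \ldots)] = [g(x_0, \ldots)]
\end{equation}
for every smooth function $g$ of the action variables with compact support in that set.

Since $\sum e_i = 0$, the function $h$ vanishes for $x_0 \leq a_0$. By \eqref{e:theta}, the derivatives of $\theta_{c_i}(x/\ell_i)$ at the points of $x_0 + \mu\Z$ add up to $-1/\mu$. It follows that $\sum_{l \in \Z} h(x_0 + l\mu, \ldots)$ is independent of $x_0$. It therefore equals $\mu^{-1} \int h\, dx_0 = 0$. Consequently
$$g = \sum_{l \geq 0} h(x_0 - l\mu, \ldots)$$
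is smooth and has compact support in the set above. Since $h = g(x_0, \ldots) - g(x_0 - \mu, \ldots)$, the lemma follows from \eqref{e:chek}.
\end{proof}

\subsection{One relation in many coordinate planes}

We make three more choices, still independent of $k$.

First, choose a compactly supported radial function $v$ such that $v - \theta_a$ is non-increasing on $[0,\infty)$ for every $\mu \in [\mu_0, \mu_1]$. Put
$$H = \Delta v + U.$$
This radial function has integral zero. Let $D$ be an open disc about the origin containing $[0,2]^2$ and $\supp H$.

Second, consider the finite products of elements of the form
$$(g\, \phi^1_G\, g^{-1})(g'\, \phi^1_{-G}\, g'^{-1}),$$
with $G \in C_c^\infty(D)$ radial and $g, g' \in \Ham_c(D)$. They form a non-trivial normal subgroup of $\ker(\Cal)$. By (P4), this subgroup contains $(\phi^1_H)^{-1}$. So there are an integer $\ell$, radial functions $H_1, \ldots, H_\ell \in C_c^\infty(D)$, and $g_1, \ldots, g_\ell \in \Ham_c(D)$, such that
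\begin{equation}\label{e:rel}
H_1 + \cdots + H_\ell = H, \qquad \phi^1_{H_1 \circ g_1^{-1}} \cdots \phi^1_{H_\ell \circ g_\ell^{-1}} = \Id.
\end{equation}

Third, choose a compactly supported radial function $\rho$, with values in $[0,1]$, that equals $1$ on $D$. Choose an integer $L \geq 1$ such that the annulus $\{a + \mu_1 < x < a + L - \mu_1\}$ contains a translate of $\supp \rho$. Put
$$\beta = \theta_{a+1} - \theta_a, \qquad \alpha = \theta_{a+L} - \theta_a.$$
Both functions are non-negative, and $\alpha = 1$ on that annulus.

Now let $k \geq 1$. For functions $A, B$ on $\C$, which may also depend on $\mu$, write
$$\langle A, B \rangle = \big[ A(z_0)\, B(z_1)\, \rho(x_2) \cdots \rho(x_k)\, f \big] \in \mathcal{Z}.$$
Interchanging $z_0$ and $z_1$ shows that $\langle A, B \rangle = \langle B, A \rangle$.

\begin{lem}\label{l:key}
For every $k \geq 1$, we have $k \langle \beta, H \rangle \leq (\ell - 1) \langle \Delta\theta_a, \rho \rangle$.
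\end{lem}

\begin{proof}
Put $\Pi = \rho(x_1) \cdots \rho(x_k) f$ and $h_j = \sum_{i=1}^k H_j(x_i)$. We first prove that, for a sufficiently large constant $c$,
\begin{equation}\label{e:twist}
\sum_{j=1}^{\ell} \big[ \theta_{c + h_j}(x_0)\, \Pi \big] \leq \big[ \theta_c(x_0/\ell)\, \Pi \big].
\end{equation}

By \eqref{e:rel}, running the flow of $-H_j \circ g_j^{-1}$ for $q \in [j-1,j]$ gives a loop in $\Ham_c(D)$, parametrized by $\R/\ell\Z$. By (P4) there is a homotopy $\gamma_{s,q}$ from the constant loop at the identity to this loop. We take it to be smooth on each rectangle $[0,1] \times [j-1,j]$. Let $C_0$ bound the absolute values of its $q$-Hamiltonians, and fix $c > a + \mu_1 + 2kC_0 + 2$.

For each $N$, take $\psi$ as in (P1), with $\epsilon = 1/N$, on the disc $\{x_0 \leq 2c\}$. Its image lies in $[\eta, 1-\eta] \times (0,\infty)$ for some $\eta > 0$ that depends on $N$. Reparametrize $q$ by a non-decreasing smooth map of slope at most $2$ that equals $j$ near each integer $j$ and is the identity outside the $\eta$-neighborhood of the integers. This makes the homotopy smooth.

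Let the reparametrized homotopy act diagonally on $(z_1, \ldots, z_k)$, and let $K_{s,q}$ and $G_{s,q}$ be the resulting Hamiltonians on $\C^k$. For every $N$ we have $|K_{s,q}| \leq 2kC_0$, and
\begin{equation}\label{e:K}
K_{1,q}(g_j z_1, \ldots, g_j z_k) = -h_j \qquad \text{for } q \in [j-1+\eta,\, j-\eta].
\end{equation}

Use $P_\ell$ in the variable $z_0$, so that $p = x_0/\ell$, and define
$$V_N = \theta_c(p + K_{1,q})\, \Pi.$$
This function is smooth, because its first factor equals $1$ near $z_0 = 0$. Let $\chi(p)$ have compact support in $(0,\infty)$ and equal $1$ for $|p - c| \leq \mu_1 + 2kC_0 + 1$.

The flow of $\chi(p) G_{s,q}$ moves $z_0$ only inside a fixed annulus, moves each $z_i$ only inside $D$, and fixes $w$. In particular it preserves $\Pi$. On the shell $\{|p - c| \leq \mu_1\}$ it is given by \eqref{e:susp}. So its time-one map takes this shell onto $\{|p + K_{1,q} - c| \leq \mu_1\}$, and takes the inside of the first shell onto the inside of the second. It therefore pulls $V_N$ back to $\theta_c(p)\Pi$. By (R3),
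$$[V] = [\theta_c(x_0/\ell)\, \Pi].$$

Push the $j$-th function on the left of \eqref{e:twist} forward by
$$(z_0, z_1, \ldots, z_k, w) \mapsto \big( P_\ell(\psi(z_0) + (j-1,0)),\; g_j z_1, \ldots, g_j z_k,\; w \big).$$
The $\ell$ resulting functions are supported in different sectors of the $z_0$-plane. By (P1) and \eqref{e:K}, the value of $V_N$ at the image point is at least
$$\theta_c(x_0 + 1/N - h_j)\, \Pi \geq \theta_{c+h_j}(x_0)\, \Pi - O(1/N).$$
Since $V_N \geq 0$, the sum of the push-forwards is at most $V_N + O(1/N)$. Rules (R1)--(R3) now give \eqref{e:twist}.

To finish, apply Lemma \ref{l:trans} to
$$\Big( \sum_{j=1}^{\ell} \theta_{c+h_j}(x_0) - \theta_c(x_0/\ell) - \beta(x_0) \sum_{j=1}^{\ell} h_j + (\ell-1)\, \Delta\theta_a(x_0) \Big)\, \Pi.$$
The coefficients inside the parentheses add up to $\ell - 1 - 0 - (\ell-1) = 0$. The integral in $x_0$ vanishes, since $\int \beta = 1$, $\int \Delta\theta_a = 0$ and $\int \theta_c(x_0/\ell)\, dx_0 = \ell \int \theta_c$. So this function has class zero, and \eqref{e:twist} becomes
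$$\Big[ \beta(x_0) \sum_j h_j\, \Pi \Big] \leq (\ell-1) \langle \Delta\theta_a, \rho \rangle.$$
Finally, $\sum_j h_j = \sum_{i=1}^k H(x_i)$ and $H\rho = H$. Permuting the coordinates $z_1, \ldots, z_k$ shows that the left-hand side is $k \langle \beta, H \rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:one}]
Put $\kappa = \langle \beta, \Delta\theta_a \rangle$. Lemma \ref{l:pack}(1), applied in the variable $z_1$ to $\theta_a$ and to $v - \theta_a$, gives
\begin{equation}\label{e:low}
0 \leq \kappa \leq \langle \beta, \Delta v \rangle.
\end{equation}

Let $\rho_*$ be a translate of $\rho$ supported in the annulus on which $\alpha = 1$. It commutes with $\alpha$, and $\alpha - \rho_* \geq 0$. Lemma \ref{l:pack}(1), in the variable $z_0$, gives $\langle \Delta\theta_a, \alpha - \rho_* \rangle \geq 0$. By Lemma \ref{l:trans}, $\langle \alpha, B \rangle = L \langle \beta, B \rangle$ for every compactly supported radial $B$, which may depend on $\mu$. Hence
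\begin{equation}\label{e:up}
\langle \Delta\theta_a, \rho \rangle = \langle \Delta\theta_a, \rho_* \rangle \leq \langle \Delta\theta_a, \alpha \rangle = \langle \alpha, \Delta\theta_a \rangle = L\kappa.
\end{equation}

Substituting \eqref{e:low} and \eqref{e:up} in Lemma \ref{l:key}, we obtain
$$k\kappa + k \langle \beta, U \rangle \leq (\ell-1) L \kappa.$$
The integers $\ell$ and $L$ were chosen before $k$. Put $m_0 = \ell L + 3$. For $m \geq m_0$ we have $k \geq \ell L$. As $\kappa \geq 0$, it follows that $k \langle \beta, U \rangle \leq 0$.

Let $Q = (Q_N)$ be as in Lemma \ref{l:pack}(2). By (R2), $\langle \alpha, Q \rangle \geq 0$. Therefore
$$\langle \alpha, Q \rangle \leq k \langle \alpha, Q \rangle \leq k \langle \alpha, U \rangle = Lk \langle \beta, U \rangle \leq 0.$$
By the definition of the order, the paths generated by
$$F_N = N\, \alpha(x_0)\, Q_N(z_1)\, \rho(x_2) \cdots \rho(x_k)\, f$$
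have uniformly bounded upper energy in a fixed ball.

The functions $F_N$ are non-negative. After a fixed translation and permutation of the coordinates, $F_N \geq c_0 N$ on a neighborhood of $\Gamma \times [0,2]^{2m-2}$, where $c_0 > 0$ is independent of $N$. Given $N$, choose $N' \geq N/c_0$ and let $O_N$ be the neighborhood that belongs to $F_{N'}$. Every $F \leq N$ supported in $O_N$ satisfies $F \leq F_{N'}$. The proposition follows from (E2).
\end{proof}

\section{Proofs of the applications}\label{s:appl}

\begin{proof}[Proof of Theorem \ref{t:formula}]
Put $c = \Cal(\phi)$. Replacing $\phi$ by its inverse if necessary, assume that $c \geq 0$. Fix $\epsilon \in (0,1)$. The group $\Ham_c(M)$ acts transitively on $M$. We can therefore find finitely many disjoint, relatively compact open sets $U_i$, of total volume greater than $(1-\epsilon)\Vol(M)$, and $g_i \in \Ham_c(M)$ with $g_i(\overline{U_i}) \subset B$.

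Fix a Riemannian metric on $M$. For $\eta > 0$ choose a smooth function $G = \sum G_i$ such that
$$0 \leq G \leq \frac{c}{(1-\epsilon)\Vol(M)}, \qquad \int G\, \omega^n = c,$$
and each $G_i$ is supported in a finite disjoint union of open subsets of $U_i$ of diameter less than $\eta$. Then
$$\zeta = \prod_i g_i\, \phi^1_{G_i}\, g_i^{-1}$$
lies in $\Ham_c(B)$ and has Calabi invariant $c$.

As $\eta \to 0$, each $\phi^1_{G_i}$ tends uniformly to the identity. Hence $d_{C^0}(\zeta, \Id) \to 0$, and $d_M(\zeta, \phi^1_G) \to 0$ by the last inequality in \eqref{e:basic}. Applying Theorem \ref{t:main} to $\phi\zeta^{-1}$ gives
$$\Vert \phi \Vert_M \leq 8r\, d_{C^0}(\phi, \zeta) + d_M(\zeta, \phi^1_G) + \frac{c}{(1-\epsilon)\Vol(M)}.$$
Let $\eta \to 0$ and then $\epsilon \to 0$.

We recall the proof of the lower bound. If $M$ is open and $\Cal$ descends, it is immediate from the definitions. Suppose that $M$ is closed, and let $H$ be supported in $B$ and generate $\phi$. Since $B$ is displaceable, the spectral invariants of the iterates of $H$ are bounded \cite{Os, EP03}. By the shift property, the mean-normalization of $H$ has asymptotic spectral invariant $-c/\Vol(M)$. By descent, so does every mean-normalized Hamiltonian generating $\phi$. The Hofer length of such a Hamiltonian is therefore at least $c/\Vol(M)$.
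\end{proof}

The next three proofs use the following observation. Given $\phi \in \Ham_c(B(r))$, choose $\zeta_j \in \Ham_c(B(2^{-j}r))$ with $\Cal(\zeta_j) = \Cal(\phi)$, taking $\zeta_0 = \phi$. By Theorem \ref{t:main},
\begin{equation}\label{e:approx}
\phi_j := \zeta_j^{-1}\phi \to \phi \text{ uniformly}, \qquad \Vert \phi_j \Vert_{B(Rr)} \leq 16r^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:lsc}]
Choose a small ball $B \subset M$ whose radius satisfies $16r^2 < \epsilon$. Choose $\phi \in \Ham_c(B)$ with $\Cal(\phi) > A \Vol(M)$. By Theorem \ref{t:formula}, $\Vert \phi \Vert_M > A$. The sequence in \eqref{e:approx} has the remaining properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:spec}]
For (1), apply Theorem \ref{t:main} to $\phi\psi^{-1}$. Part (2) follows from \eqref{e:approx}.

In (3), $c$ is bounded on the Calabi kernel of $B(r)$, so by homogeneity it vanishes there. It thus descends to a homogeneous quasimorphism of the quotient $\R$, which is additive because $\R$ is abelian. This additive function is continuous, since $c$ is Lipschitz along an autonomous flow with non-zero Calabi invariant. Hence it is linear.
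\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hameo}]
By Theorem \ref{t:main}, the map $\zeta_{j+1}^{-1}\zeta_j$ is generated by a Hamiltonian $H_j$ that is compactly supported in $B(2^{-j}Rr)$ and has Hofer length at most $17 \cdot 4^{-j} r^2$. The total integral of $H_j$ is the Calabi invariant of this map, which is zero.

Reparametrize $H_j$ so that it runs in the interior of the time interval $[1 - 2^{-j}, 1 - 2^{-j-1}]$. The partial sums of $\sum_{j \geq 0} H_j$ converge in the required norm. Their flows and the inverse flows converge uniformly, because the supports of the $H_j$ shrink to a point. Their time-one maps are the maps $\phi_j$ of \eqref{e:approx}, which converge to $\phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pack}]
Given $k$, apply Theorem \ref{t:well} with $J = 1$ and $N = 2k+1$. Choose a smooth simple closed curve $\sigma \subset (-\frac12, \frac32)^2$ that encloses area $1$ and is so close to the boundary of $[0,1]^2$ that the product $\sigma^m$ lies in $O$. The torus $\sigma^n$ is Hamiltonian isotopic in $\Omega_0$ to the product of $n$ round circles of area $1$.

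Its translates by $0, -2, \ldots, -2k$ in the $p$ direction are pairwise disjoint. They lie in $\Omega$ and are Hamiltonian isotopic there. Their images in $X$ are the required tori.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} H. Alizadeh, \emph{Hamiltonian fragmentation in dimension four with application to spectral estimators}, arXiv:2307.02655.

\bibitem{Ba} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).

\bibitem{BEP} P. Biran, M. Entov and L. Polterovich, \emph{Calabi quasimorphisms for the symplectic ball}, Commun. Contemp. Math. 6 (2004).

\bibitem{Br} J. Brendel, \emph{Hamiltonian classification of toric fibres and symmetric probes}, preprint, 2023.

\bibitem{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. 380 (2021).

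\bibitem{Ch} Yu. Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. 223 (1996).

\bibitem{CGHMSS} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022).

\bibitem{CGHS1} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. 199 (2024).

\bibitem{CGHS2} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, \emph{PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric}, arXiv:2102.04404.

\bibitem{Ed} O. Edtmair, \emph{Packing stability and the subleading asymptotics of symplectic Weyl laws}, preprint, 2025.

\bibitem{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006).

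\bibitem{ElP93} Y. Eliashberg and L. Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. 4 (1993).

\bibitem{ElP00} Y. Eliashberg and L. Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).

\bibitem{EP03} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem{EPP} M. Entov, L. Polterovich and P. Py, \emph{On continuity of quasi-morphisms for symplectic maps}, arXiv:0904.1397.

\bibitem{Gu} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008).

\bibitem{H93} H. Hofer, \emph{Estimates for the energy of a symplectic map}, Comment. Math. Helv. 68 (1993).

\bibitem{HZ} H. Hofer and E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Ka} Y. Kawamoto, \emph{On $C^0$-continuity of the spectral norm for symplectically non-aspherical manifolds}, arXiv:1905.07809.

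\bibitem{Le} F. Le Roux, \emph{Six questions, a proposition and two pictures on Hofer distance for Hamiltonian diffeomorphisms on surfaces}, Contemp. Math. 512 (2010).

\bibitem{Ma} P.-A. Mailhot, \emph{The spectral diameter of a Liouville domain}, arXiv:2205.04618.

\bibitem{Mc02} D. McDuff, \emph{Geometric variants of the Hofer norm}, J. Symplectic Geom. 1 (2002).

\bibitem{Mc10} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. 85 (2010).

\bibitem{OM} Y.-G. Oh and S. M\"uller, \emph{The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology}, J. Symplectic Geom. 5 (2007).

\bibitem{Os} Y. Ostrover, \emph{A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds}, Commun. Contemp. Math. 5 (2003).

\bibitem{P} L. Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{PS} L. Polterovich and E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).

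\bibitem{Schl} F. Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, 2005.

\bibitem{Sc} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000).

\bibitem{Se1} S. Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013).

\bibitem{Se2} S. Seyfaddini, \emph{Descent and $C^0$-rigidity of spectral invariants on monotone symplectic manifolds}, arXiv:1207.2228.

\bibitem{Sh} E. Shelukhin, \emph{Viterbo conjecture for Zoll symmetric spaces}, Invent. Math. 230 (2022).

\bibitem{Si} J.-C. Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem{Tr} L. Traynor, \emph{Symplectic packing constructions}, J. Differential Geom. 42 (1995).

\bibitem{Wu} J. Wu, \emph{Aspherical symplectic manifolds with positive first Chern degree}, arXiv:2610.34998.

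\end{thebibliography}

\end{document}
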